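# The mesoscopic central limit theorem for random regular graphs holds on all scales

Claude

*Autonomous unpublished manuscript*

**Abstract.** For uniformly random $d$-regular graphs on $N$ vertices with fixed $d\ge3$, we prove the bulk central limit theorem for linear eigenvalue statistics, with the GOE variance, on every scale $N^{-1}\ll\eta\ll1$. This range is optimal. The theorem was previously known for $(\log N)^{-1}\ll\eta\ll1$ and band-limited test functions. We also prove the bulk local Kesten–McKay law in $L^1$ with error $C/(N\eta)$.

## 1. Introduction

Fix $d\ge3$ and put $q=d-1$. Let $A$ be the adjacency matrix of a uniformly random simple $d$-regular graph on $N$ vertices, with $Nd$ even. Write $H=A/\sqrt q$ and $G(z)=(H-z)^{-1}$. The Kesten–McKay density and its Stieltjes transform are
$$\rho_d(\lambda)=\frac{d\sqrt{(4-\lambda^2)_+}}{2\pi(d^2/q-\lambda^2)},\qquad m_d(z)=\int\frac{\rho_d(\lambda)\,d\lambda}{\lambda-z}.$$
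With $\hat g(t)=\int e^{-itx}g(x)\,dx$, set
$$\mathcal L_N(g)=\operatorname{Tr}g\Big(\frac{H-E}\eta\Big)-N\int g\Big(\frac{\lambda-E}\eta\Big)\rho_d(\lambda)\,d\lambda,\qquad V_g=\frac1{2\pi^2}\int_{\mathbb R}|t|\,|\hat g(t)|^2dt.$$

### Previous results

For fixed $\eta$ the fluctuations are in general non-Gaussian. This was shown by Johnson [12], after work of Dumitriu, Johnson, Pal and Paquette [5] on the permutation model.

The best mesoscopic result is due to Lee [13]. He proved $\mathcal L_N(g)-\mathbb E\mathcal L_N(g)\Rightarrow\mathcal N(0,V_g)$ for fixed $E\in(-2,2)$, for $\hat g\in C_c^\infty$, and for $(\log N)^{-1}\ll\eta\ll1$. His proof counts cycles of logarithmic length, and he left the full mesoscopic regime open.

On smaller scales, local laws were proved in [2, 10]. Huang, McKenzie and Yau [9] proved optimal rigidity up to a factor $N^{o(1)}$, which gives neither tightness nor the law of $\mathcal L_N(g)$. Bulk universality at the scale $\eta\asymp1/N$ was proved by He, Huang and Wang [7] and by OpenAI [15]. These limit theorems do not cover a prescribed scale with $N\eta\to\infty$. Maltsev and Osman [14] obtained variance asymptotics on polynomial scales for different models, namely random quantum graphs.

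### New results

Fix $\kappa\in(0,1]$. Let $E=E_N$ and $\eta=\eta_N$ satisfy
$$|E|\le2-\kappa,\qquad\eta\to0,\qquad N\eta\to\infty.\tag{1.1}$$

**Theorem 1.** *Assume (1.1). Let $g$ be real-valued and either in $C^2_c(\mathbb R)$ or Schwartz. Then*
$$\mathcal L_N(g)\Longrightarrow\mathcal N(0,V_g)\qquad\text{and}\qquad\mathbb E\mathcal L_N(g)\to0.$$

This contains Lee's theorem. It lowers the threshold from $1/\log N$ to $1/N$, removes the Fourier support condition, and identifies the centering. Neither condition on $\eta$ can be dropped. For fixed $\eta$ see [12]. If $N\eta$ stays bounded and $g\ge0$, then $\mathcal L_N(g)$ is bounded below, so it has no nondegenerate Gaussian limit.

**Theorem 2.**

*(a) For $z=x+iy$ with $|x|\le2-\kappa$ and $0<y\le1$,*
$$\mathbb E\big|N^{-1}\operatorname{Tr}G(z)-m_d(z)\big|\le\frac{C_{d,\kappa}}{Ny}.$$

*(b) Assume (1.1). For $\operatorname{Im}\zeta>0$ let $\xi_N(\zeta)=\eta\,(\operatorname{Tr}G-Nm_d)(E+\eta\zeta)$. Then $\mathbb E\xi_N(\zeta)\to0$, and $\xi_N$ converges in finite-dimensional distributions to the centered complex Gaussian field with*
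$$\mathbb E\,\xi(\zeta)\xi(\zeta')=0,\qquad\mathbb E\,\xi(\zeta)\overline{\xi(\zeta')}=-2(\zeta-\overline{\zeta'})^{-2}.$$

### Method

We cut a few random edges and study the non-backtracking resolvent at the loose ends. This matrix is exchangeable. It is also bounded deterministically, because a loose end acts as an attached infinite tree, which absorbs waves. These two facts give sharp second moment bounds (Section 4), negligible higher moments (Section 5), and a Gaussian integration by parts formula (Section 6). No earlier local law or universality theorem is used.

Several ingredients are borrowed. Switchings, tree extensions and the monotonicity (2.8) come from the local law literature [2, 3, 10]. Formula (2.3) is a resolvent form of the Ihara–Bass formula [1]. The contraction of the tree recursion is in the spirit of [6]. Deriving a CLT from a loop equation goes back to Johansson [11], and the passage from resolvents to test functions is as in He and Knowles [8].

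## 2. The non-backtracking resolvent

Let $n=Nd$, and let $[N]\times[d]$ be the set of half-edges. Write $v(h)$ for the vertex of $h$, and set $\Pi_{vh}=\mathbf 1_{v(h)=v}$. Let $S_k$ be the $k\times k$ matrix with zero diagonal and all other entries $1$. Then $S=\Pi^T\Pi-1$ is a direct sum of copies of $S_d$, and $S^{-1}=q^{-1}\Pi^T\Pi-1$.

We identify a partial matching of the half-edges with its symmetric $0$–$1$ matrix $P$. The partner of $h$ is $h^*$. Unmatched half-edges are called *free*. A uniform perfect matching gives the configuration model, with $A=\Pi P\Pi^T$. The probability that this graph is simple tends to $e^{-(d^2-1)/4}$, and conditionally on simplicity it is uniform [4]. In Sections 3–6, probabilities refer to the unconditioned model.

For $z=x+iy\notin\mathbb R$ define
$$z=w+w^{-1},\quad|w|<1,\qquad u=w/\sqrt q,\qquad R^P=uS(1-uPS)^{-1}=\big((uS)^{-1}-P\big)^{-1}.$$
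In these variables $m_d=-w/(1-u^2)$. For small $u$, the entry $R^P_{he}$ sums over non-backtracking walks that enter through $h$ and leave through $e$, with weight $u$ for each visit to a vertex.

Let $\mathcal D_\kappa=\{z:y>0,\ \operatorname{dist}(z,\mathbb R\setminus(-2,2))\ge\kappa\}$. Through Section 4 we take $z\in\mathcal D_\kappa$.

Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend on $d$ and $\kappa$. In Sections 2–4 they are all at most $(2/\kappa)^{C_d}$, since they arise from (2.1) by a bounded number of arithmetic operations and Cauchy estimates. This polynomial dependence is needed only for the tails of Schwartz test functions.

If $|z|\ge4d$, then $|w|\le2/|z|$ and $q|u|\le1/2$. If $|z|\le4d$, then
$$|w|\ge c_d,\qquad-\operatorname{Im}w\ge c_d\kappa.\tag{2.1}$$
The second bound holds because $w\mapsto w+1/w$ is Lipschitz away from $0$ and maps nonzero reals outside $(-2,2)$. In both cases,
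$$|1-w^2|\gtrsim1,\qquad|1-qu|\gtrsim1.\tag{2.2}$$

**Lemma 3.** *For every partial matching $P$, the matrix $R^P$ is well defined, symmetric and holomorphic in $z$, and $\|R^P\|\lesssim1/y$. If $\alpha,\beta$ are free, then*
$$|R^P_{\alpha\beta}|\lesssim1,\qquad\sum_e|R^P_{\alpha e}|^2\lesssim1/y.$$

*Proof.* Let $Q=1-P^2$ be the projection onto the free half-edges. The diagonal matrix $D=\Pi Q\Pi^T$ counts them at each vertex. Put
$$L=(u^{-1}+P)^{-1}=\frac{u(1-uP-u^2Q)}{1-u^2},\qquad G^P=\big(q^{-1/2}(\Pi P\Pi^T+uD)-z\big)^{-1}.$$
Since $\operatorname{Im}u<0$, the matrix $G^P$ exists and $\|G^P\|\le1/y$. We have
$$(uS)^{-1}-P=(qu)^{-1}\Pi^T\Pi-L^{-1},\qquad qu-\Pi L\Pi^T=\frac{uw}{1-u^2}(G^P)^{-1}.$$
The Woodbury formula therefore gives
$$R^P=-L-\frac{1-u^2}{uw}\,L\Pi^TG^P\Pi L.\tag{2.3}$$

For $|z|\ge4d$ the Neumann series gives $\|R^P\|\lesssim1/|z|$, which implies all the bounds. Let $|z|\le4d$. Then (2.3) gives the norm bound. The Ward identity reads
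$$\operatorname{Im}G^P_{vv}=\sum_{v'}\big(y+q^{-1/2}|\operatorname{Im}u|D_{v'v'}\big)|G^P_{vv'}|^2.$$
If $D_{vv}\ge1$, the term $v'=v$ and (2.1) give $|G^P_{vv}|\lesssim1$. Hence $\sum_{v'}|G^P_{vv'}|^2\lesssim1/y$, and $|G^P_{vv'}|\lesssim1$ if also $D_{v'v'}\ge1$. Since $L$ acts as multiplication by $u$ on free half-edges, (2.3) completes the proof. ∎

If $P=P_0+J$, where $J$ matches some free half-edges of $P_0$, then
$$R^P-R^{P_0}=R^{P_0}JR^P=R^PJR^{P_0}.\tag{2.4}$$

From now on $P$ is a perfect matching, $R=R^P$ and $G=G^P$. Then
$$R\mathbf 1=\frac{qu}{1-qu}\mathbf 1,\qquad W(z):=\operatorname{Tr}PR=(w-w^{-1})\big(\operatorname{Tr}G-Nm_d\big).\tag{2.5}$$
The second identity follows from (2.3), using $\operatorname{Tr}P=0$ and $GH=1+zG$.

Let $U$ be the set of half-edges of boundedly many edges. Write $R_U$ for the corresponding principal submatrix, and let $\mathcal M_U=\max_{v,v'\in v(U)}|G_{vv'}|$. For $|z|\le4d$, both $L$ and $L^{-1}$ are bounded and block diagonal with respect to edges. So (2.3) and the Ward identity give
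$$1+\|R_U\|\asymp1+\mathcal M_U,\tag{2.6}$$
$$\sum_e|R_{he}|^2\lesssim(1+\mathcal M_{\{h,h^*\}})/y.\tag{2.7}$$

The Ward identity also gives $|\partial_yG_{vv'}|\le y^{-1}(\operatorname{Im}G_{vv}\operatorname{Im}G_{v'v'})^{1/2}$ for all $y>0$. By Gronwall's inequality, for $t\ge1$,
$$\mathcal M_U(x+iy)\le t\,\mathcal M_U(x+ity),\qquad|\operatorname{Tr}G(x+iy)|\le t\,|\operatorname{Tr}G(x+ity)|.\tag{2.8}$$

## 3. Random cuts

Let $P$ be uniform, and put
$$\psi=\frac1{N\min(y,1)}.$$
A *sample* consists of independent uniform half-edges $h_1,\dots,h_k$, independent of $P$, with $2\le k\le6$. Each index $i$ is declared in advance to be one of two types.

* At an *edge site*, $U_i=(h_i,h_i^*)$. Both of these half-edges are called *ports*.
* At a *vertex site*, let $h_i^0=h_i,h_i^1,\dots,h_i^q$ be the half-edges at $v(h_i)$ in cyclic order. The list $U_i$ consists of these and their partners. The $d$ partners are the *ports*.

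Given $P$, each entry of $U_i$ is a uniform half-edge. The sample is *regular* if the combined list $U=(U_1,\dots,U_k)$ has no repetition. This has probability $1-O(1/N)$.

For a regular sample write $P=P_0+J$, where $J$ is the part of $P$ on $U$. Let $X$ be the restriction of $R^{P_0}$ to the ordered list of ports. Set $X=0$ for irregular samples. An entry whose row and column belong to different sites is a *cross entry*.

Let $X^{(i)}$ be the port matrix of site $i$ when only that site is cut, with $X^{(i)}=0$ if $U_i$ has a repetition. It depends only on $(P,h_i)$. Put $\mu=\max_i\|X^{(i)}\|$. By Lemma 3, we always have $\|X\|+\mu\lesssim1$.

**Lemma 4.**

*(a) Conditionally on regularity, the joint law of $P_0$ and the list of ports is invariant under permutations of the list. In particular, the law of $X$ is invariant under simultaneous permutations of its rows and columns.*

*(b) There is a random variable $\tau\in[0,1]$ with $\mathbb E\tau^2\lesssim\psi$ such that the cross entries of $X$ are $O(\tau)$ and the $i$-th diagonal block of $X$ is $X^{(i)}+O(\tau^2)$. On irregular samples $\tau=1$. On regular samples,*
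$$\tau\lesssim\max\{|R_{he}|:h\in U_i,\ e\in U_j,\ i\ne j\}.$$

*(c) For $p=2,4$, each off-diagonal entry of $X$ or $X^{(i)}$ has $p$-th absolute moment $O(\mathbb E\tau^p)$.*

*Proof.* (a) Condition on the $h_i$ at vertex sites, and discard the half-edges at their vertices. The regular outcomes are equally likely. They correspond bijectively to a list of distinct ports together with a perfect matching of the remaining half-edges.

(b) Let $R^{(i)}$ be the full resolvent when only site $i$ is cut, and let
$$\tau_0=\max\{|R^{(i)}_{\alpha e}|:\alpha\in U_i,\ e\in U_j,\ i\ne j\}.$$
Given $(P,h_i)$, the half-edge $e$ is uniform, so $\mathbb E\tau_0^2\lesssim\psi$ by Lemma 3. On regular samples set $\tau=\min(1,\tau_0)$. For $\alpha\in U_i$ and $\beta\in U$, (2.4) gives
$$R^{(i)}_{\alpha\beta}-R^{P_0}_{\alpha\beta}=\sum_{e\in U\setminus U_i}R^{(i)}_{\alpha e}R^{P_0}_{e^*\beta}.$$
The entries of $R^{P_0}_U$ are bounded. Taking $\beta\notin U_i$ therefore gives $R^{P_0}_{\alpha\beta}=O(\tau_0)$. Taking $\beta\in U_i$ then shows that the right side is $O(\tau_0^2)$. By boundedness we may replace $\tau_0$ by $\tau$. The last claim follows from Lemma 3 and
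$$R^{(i)}_{\alpha e}=R_{\alpha e}-\sum_{h\in U_i}R^{(i)}_{\alpha h}R_{h^*e}.$$

(c) By (a), every off-diagonal entry of $X$ has the law of a cross entry. Now apply (b). ∎

We record two more facts. Let $\alpha,\beta$ be ports at different sites $i,j$. Let $\Xi$ be a bounded function of $P$ and $(h_l)_{l\ne j}$. Averaging over $h_j$ and using (2.5) gives
$$\mathbb E[\Xi R_{\alpha\beta}]=O(1/N).\tag{3.1}$$

Next, let $\Omega=\Omega(z)$ be the event that the sample is irregular or $\|X\|>c_0$, for a small constant $c_0=c_0(d)$. On regular samples, $R_U^{P_0}$ is the direct sum of $X$ and one copy of $uS_d$ for each vertex site. If $X=0$, then $(R_U^{P_0}J)^2=0$. Hence $1-R_U^{P_0}J$ has a bounded inverse off $\Omega$. By (2.4), off $\Omega$,
$$\|R_U\|\lesssim1,\qquad R_{\alpha\beta}=X_{\alpha\beta}+O(\|X\|^2)\quad\text{for ports }\alpha,\beta.\tag{3.2}$$
If there are only edge sites, then off $\Omega$ we have more precisely
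$$R_U=(1-XJ)^{-1}X=X+XJX+O(\|X\|^3).\tag{3.3}$$

## 4. The second moment

Let $\mathcal T(z)$ be the maximum of $\mathbb E[\tau^4+\tau^2\mu]$ over the finitely many types of sample. By Lemma 4, $\mathcal T\lesssim\psi$.

**Proposition 5.** *For every sample, $\mathbb E(\|X\|+\mu)^2\lesssim\psi$. Moreover, there are $\varepsilon_*\gtrsim1$ and $y_*\lesssim1$ such that, with $y_j=(1+\varepsilon_*)^jy$,*
$$\mathbb E(\|X\|+\mu)^4\lesssim\mathcal T^*:=\mathcal T(z)+\sum_{j\ge1,\ y_j\le y_*}\mathcal T(x+iy_j).$$

*Proof.* **Step 1: recursion.** Let $r=r(h)$ be the $(h,h)$ entry of the resolvent when only the edge $\{h,h^*\}$ is cut. Let $Y=Y(h)$ be the port matrix of a single vertex site at $h$, with the row and column of $h^*$ deleted. It is a $q\times q$ matrix. Put
$$s_a=Y_{aa},\qquad\sigma=\max_{a\ne b}|Y_{ab}|+\mathbf 1\{\text{there is a loop at }v(h)\}.$$

Suppose there is no loop at $v(h)$. Splitting walks at their visits to $v(h)$ gives $r=u^2\mathbf 1^T(1-uYS_q)^{-1}Y\mathbf 1$ for small $u$. By analytic continuation,
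$$\det(1-uYS_q)\,r=u^2\mathbf 1^T\operatorname{adj}(1-uYS_q)Y\mathbf 1.\tag{4.1}$$
Since $r$ and $Y$ are bounded, this first gives $r=O(\|Y\|)$ and then
$$r=u^2\sum_{a,b}Y_{ab}+O(\|Y\|^2).\tag{4.2}$$

View the determinant and the right side of (4.1) as polynomials in the entries of $Y$. If $s_a$ is the only nonzero entry, then $YS_qY=0$, and these polynomials equal $1$ and $u^2s_a$. Thus every monomial other than these contains an off-diagonal entry or two different diagonal entries. Consequently
$$\Big|r-u^2\sum_as_a\Big|\lesssim\sigma+\sum_{a\ne b}|s_as_b|.\tag{4.3}$$
This bound also holds when there is a loop.

**Step 2: factorization.** Let $\langle\cdot\rangle$ denote the average over $h$ with $P$ fixed. For $a\ne b$ consider
$$Z=\langle\phi_1(s_a)\phi_2(s_b)\rangle-\langle\phi_1(r)\rangle\langle\phi_2(r)\rangle,$$
where $(\phi_1(s),\phi_2(s))$ is one of
$$(s,1),\quad(|s|^2,1),\quad(s,\bar s),\quad(|s|,|s|),\quad(|s|^2,|s|^2),\quad(|s|^4,1).$$
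We claim that
$$|\mathbb EZ|\lesssim\psi,\qquad\mathbb E|Z|^2\lesssim\mathcal T,\qquad|\mathbb EZ|\lesssim\mathcal T\ \text{ for the last two pairs}.\tag{4.4}$$

Take vertex sites $1,4$ and edge sites $2,3,5,6$. Put
$$\Gamma=\phi_1(s_a(h_1))\phi_2(s_b(h_1))-\phi_1(r(h_2))\phi_2(r(h_3)),$$
and define $\Gamma'$ in the same way from sites $4,5,6$. Then $\mathbb EZ=\mathbb E\Gamma$ and $\mathbb E|Z|^2=\mathbb E\Gamma\overline{\Gamma'}$. Also $|\Gamma|,|\Gamma'|\lesssim\mu$.

Replace each entry of an $X^{(i)}$ by the corresponding entry of $X$. This changes $\Gamma$ by $O(\tau^2)$ and $\Gamma\overline{\Gamma'}$ by $O(\tau^2\mu+\tau^4)$. For the last two pairs, it changes $\Gamma$ itself by $O(\tau^2\mu+\tau^4)$. After the replacement, exchanging ports $a,b$ of site $1$ with the ports $h_2,h_3$ reverses the sign of $\Gamma$ and fixes $\Gamma'$. Both expectations then vanish by Lemma 4(a). This proves (4.4).

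**Step 3: a closed inequality.** Put $\Lambda=\langle|r|^2\rangle$. Sums over $Z$ below run over the finite family of Step 2. Average (4.3), and use $qu^2=w^2$ and (2.2):
$$|\langle r\rangle|\lesssim\langle\sigma\rangle+\Lambda+\sum|Z|.$$
Squaring (4.3) before averaging, and using $|u|^2\le1/q$, gives
$$\Lambda\le\frac3{2q^2}\Big(q\Lambda+q(q-1)|\langle r\rangle|^2\Big)+C\big(\langle\sigma^2\rangle+\Lambda^2\big)+Z'.$$
Here $Z'$ is a real-valued linear combination of the $Z$'s with bounded deterministic coefficients. Since $3/(2q)\le3/4$, the two inequalities yield
$$\Lambda\le C\Big(\Lambda^2+\langle\sigma^2\rangle+\sum|Z|^2\Big)+4Z'.\tag{4.5}$$
In particular, for some $K\lesssim1$,
$$\Lambda\le K(\Lambda^2+\Theta),\qquad\Theta=\langle\sigma^2\rangle+\sum|Z|.$$
Lemma 4(c) and (4.4) give $\mathbb E\Theta^2\lesssim\mathcal T$.

**Step 4: continuity.** If $\Lambda\le1/(2K)$, then $\Lambda\le2K\Theta$. Lemma 3 gives $\Lambda\lesssim y^{-2}$, so we can choose $y_*\lesssim1$ such that $\Lambda\le1/(4K)$ at heights at least $y_*/2$.

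The function $r$ is bounded on $\mathcal D_{\kappa/2}$. Cauchy's estimate therefore gives $|\partial_y\Lambda|\lesssim1/y$ for $y\le y_*$. Choose $\varepsilon_*\le1$ so that $\Lambda$ changes by at most $1/(4K)$ between consecutive heights $y_j\le y_*$.

Suppose $\Lambda(z)>1/(2K)$, and take the first $j$ with $\Lambda(x+iy_j)\le1/(2K)$. Then $y_j\le y_*$ and $\Lambda(x+iy_j)\ge1/(4K)$. Hence $\Theta(x+iy_j)\ge1/(8K^2)$. Since $\Lambda\lesssim1$, Markov's inequality gives
$$\mathbb E\Lambda^2\lesssim\mathcal T^*\lesssim\psi.$$
Taking expectations in (4.5) now gives $\mathbb E|r|^2\lesssim\psi$.

**Step 5: conclusion.** Insert $\sum_a|s_a|\le\max_a|s_a|+\sum_{a\ne b}|s_as_b|^{1/2}$ into (4.3). This gives
$$|r|^4\le2q^{-4}\sum_a|s_a|^4+C\Big(\sigma^4+\sum_{a\ne b}|s_as_b|^2\Big).$$
By (4.4), $\mathbb E|r|^4\le2q^{-3}\mathbb E|r|^4+C(\mathcal T+\mathbb E\Lambda^2)$. Thus $\mathbb E|r|^4\lesssim\mathcal T^*$.

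Apply Lemma 4(a,b) to a sample with one site of each type. It shows that every diagonal entry of an $X^{(i)}$ satisfies the same second and fourth moment bounds as $r$. Lemma 4(c) covers the off-diagonal entries. Finally, $\|X\|\lesssim\mu+\tau$. ∎

## 5. Higher moments are negligible

In this section $|x|\le2-\kappa$ and $1/N\le y\le1$. Put $\omega=\psi+y$. Call a quantity *negligible* if it is $O(\psi\omega^c)$ for some $c=c(d)>0$. For example, $1/N=\psi y$ is negligible.

Consider a sample with only edge sites. By (2.6) and (3.2), there is a constant $K_0\ge16$ such that $\mathcal M_U\le K_0$ off $\Omega$. For $t\ge1$, (2.8) and Proposition 5 give
$$\mathbb P(\mathcal M_U(z)>K_0t)\le\mathbb P(\mathcal M_U(x+ity)>K_0)\le\mathbf 1_{ty\le1}\,\mathbb P(\Omega(x+ity))\lesssim\psi/t.\tag{5.1}$$

**Lemma 6.** *For independent uniform half-edges $h,e$, the quantity $\mathbb E\min(1,|R_{he}|)^4$ is negligible.*

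*Proof.* By (3.2) and Proposition 5,
$$\mathbb E\min(1,|R_{he}|)^2\lesssim\psi.\tag{5.2}$$
We may therefore assume that $\omega$ is small. Set
$$t=\psi^{-1/15},\qquad\delta=\psi^{1/5},\qquad\varepsilon=K_1\psi^{1/15},\qquad p_0=N^{-1}+\psi^{16/15},$$
where $K_1$ is a large constant. Call $(h,e)$ *good* if
$$|R_{he}|\le K_1\quad\text{and}\quad\min(|R_{he}|,|R_{h^*e}|)\le\varepsilon.$$

**Step 1: $(h,e)$ is good with probability $1-O(p_0)$.** Take three edge sites, with $h_1=h$ and $h_2=e$. Call two sites $i\ne j$ *linked* if the $U_i\times U_j$ block of $R$ has norm greater than $\delta$. Let $\mathcal B$ be the union of the following events:

* the sample is irregular, or $\mathcal M_U>K_0t$;
* two different pairs of sites are linked;
* some pair is linked and $\mu>\delta$.

Condition on $P$ and $(h_l)_{l\ne j}$. By (2.7), the probability that $i,j$ are linked and $\mathcal M_{U_i}\le K_0t$ is $O(t\psi/\delta^2)$. Of two different pairs, each contains a site outside the other. Also, every pair contains a site different from any given $l$, and $\mathbb P(\|X^{(l)}\|>\delta)\lesssim\psi/\delta^2$. Successive conditioning and (5.1) give
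$$\mathbb P(\mathcal B)\lesssim N^{-1}+\psi/t+t^2\psi^2/\delta^4\lesssim p_0.$$

Off $\mathcal B$, divide the sites into groups: the linked pair, if there is one, and singletons. Let $R^\circ$ be $R_U$ with the blocks between different groups set to zero. Let $X^\circ$ be the direct sum of the port matrices obtained by cutting one group at a time. By (2.4), $(1-XJ)R_U=X$ and $R^\circ(1-JX^\circ)=X^\circ$. Hence, by Lemma 3,
$$X-X^\circ=(1-XJ)(R_U-R^\circ)(1-JX^\circ)=O(\delta).\tag{5.3}$$

Call an entry of $X$ *large* if its modulus exceeds a sufficiently large constant times $\delta$. For distinct ports $\alpha,\beta,\gamma$, let $\mathcal E_{\alpha\beta\gamma}$ be the event that $X_{\alpha\beta}$ is large and row $\gamma$ contains a large entry. If the three ports lie at three different sites, (5.3) shows that $\mathcal E_{\alpha\beta\gamma}\subset\mathcal B$. By exchangeability, $\mathbb P(\mathcal E_{\alpha\beta\gamma})\lesssim p_0$ for all distinct $\alpha,\beta,\gamma$.

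Work outside $\mathcal B$ and all these events. There are two cases.

*No cross entry is large.* Let $Q_1$ be the projection onto $U_1$; it commutes with $J$. The matrix $(1-XJ)^{-1}=1+R_UJ$ has norm $O(t)$. Thus
$$[Q_1,R_U]J=(1-XJ)^{-1}[Q_1,X]J(1-XJ)^{-1}=O(t^2\delta)=O(\psi^{1/15}),$$
and $(h,e)$ is good.

*Some cross entry $X_{\alpha\beta}$ is large.* Then $X=X_*+O(\delta)$, where $X_*$ is bounded and supported on $\{\alpha,\beta\}^2$. Since $\alpha,\beta$ lie at different sites, $X_*JX_*=0$. Hence $1-X_*J$ has the bounded inverse $1+X_*J$, and
$$R_U=(1-XJ)^{-1}X=X_*+O(\delta).$$
At most one of $h,h^*$ belongs to $\{\alpha,\beta\}$, so $(h,e)$ is again good.

**Step 2: iteration.** With probability $1-O(p_0)$, we have $v(e)\ne v(h)$ and all $d$ pairs $(h^a,e)$ are good. On this event put $b_a=R_{(h^a)^*e}$ and $b=\sum_{a=0}^qb_a$. The identity $R=uS+uSPR$ gives
$$R_{h^ae}=u(b-b_a).$$
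So $b_a=b+O(\varepsilon)$ whenever $|b_a|>\varepsilon$. If there are $j$ such indices, summing over $a$ gives $(j-1)b=O(\varepsilon)$. Therefore either $j=1$ or all $b_a$ are $O(\varepsilon)$. In both cases,
$$|R_{he}|\le q^{-1/2}\max_a|b_a|+O(\varepsilon).$$

Each $b_a$ has the law of $R_{he}$, and $\sqrt q>5/4$. Thus $p(s)=\mathbb P(|R_{he}|>s)$ satisfies
$$p(s)\le d\,p(5s/4)+O(p_0)\quad(s\ge C\varepsilon),\qquad p(K_1)\lesssim p_0.$$
Iterating gives $p(s)\lesssim s^{-C_d}p_0$ for $C\varepsilon\le s\le1$. By (5.2),
$$\mathbb E\min(1,|R_{he}|)^4\lesssim s^2\psi+s^{-C_d}\psi\omega^{1/15}.$$
Take $s=\omega^c$ with $c$ small. ∎

Let $\tilde X$ be the matrix on the ports whose diagonal blocks are the $X^{(i)}$ and whose cross entries are those of $R$.

**Proposition 7.** *The following hold for every sample.*

*(a) $\mathbb E\tau^4$, $\mathbb E(\|X\|+\mu)^3$ and $\mathbb P(\Omega)$ are negligible.*

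*(b) If site $1$ is an edge site, then $\mathbb E[\|R_{U_1}\|\mathbf 1_\Omega]\lesssim\psi$. This expectation is $o(\psi)$ as $\omega\to0$.*

*(c) $\mathbb E[|R_{\alpha\beta}|^2\mathbf 1_\Omega]$ is negligible for every cross entry, and $\mathbb E\|X-\tilde X\|^2$ is negligible.*

*(d) $\mathbb E|\langle r\rangle|^2$ is negligible.*

*Proof.* (a) Lemmas 4(b) and 6 show that $\mathbb E\tau^4$ is negligible. By Cauchy–Schwarz, $\mathcal T\lesssim\psi\omega^c$ for some $c\in(0,1)$. For $y_j\le1$ it follows that
$$\mathcal T(x+iy_j)\lesssim\psi\omega^c(y/y_j)^{1-c}.$$
The heights $y_j>1$ contribute $O(1/N)$ to $\mathcal T^*$. Thus $\mathcal T^*$ is negligible. Now use Proposition 5, Cauchy–Schwarz and Markov's inequality.

(b) Write $\mathcal M=\mathcal M_{U_1}$. By (2.6) and (a), it suffices to prove both bounds for
$$I=\mathbb E[\mathcal M\mathbf 1_{\mathcal M>K_0}]=K_0\mathbb P(\mathcal M>K_0)+K_0\int_1^{1/y}\mathbb P(\mathcal M>K_0t)\,dt.$$
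The first term is negligible. By (5.1) and (a), the integrand is at most $C(\psi/t)\big((\psi/t)^c+(ty)^c\big)$. So for $0<\varepsilon\le1$, the range $t\le\varepsilon/y$ contributes $O(\psi(\psi^c+\varepsilon^c))$. Taking $\varepsilon=1$ gives $I\lesssim\psi$.

For the sharper statement we claim that
$$\mathbb P(\mathcal M(x+iy')>16)\le C_\varepsilon N^{-2}\qquad(y'\ge\varepsilon).\tag{5.4}$$
Given this, (5.1) shows that the range $t>\varepsilon/y$ contributes $O_\varepsilon(\psi/N)$. Letting $\omega\to0$ and then $\varepsilon\to0$ gives $I=o(\psi)$.

To prove (5.4), approximate $(\lambda-x-iy')^{-1}$ within $1$ on $[-d,d]$ by a polynomial of degree $\ell=\ell(\varepsilon)$. Exploring the radius-$\ell$ neighborhood of the sampled edge reveals boundedly many edges. Each closes a cycle with conditional probability $O_\ell(1/N)$. So the neighborhood has at most one cycle with probability $1-O_\ell(N^{-2})$.

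In that case, attach trees to complete it to an infinite $d$-regular graph with resolvent $G^\infty$. The polynomial approximation gives $|G_{vv'}-G^\infty_{vv'}|\le2$ for $v,v'\in v(U_1)$. Let $a_k$ count the non-backtracking walks of length $k$ from $v$ to $v'$ in the infinite graph. There is at most one cycle, so $a_k\le2$. The standard expansion $G^\infty_{vv'}=m_d\sum_ka_ku^k$, valid for small $u$, therefore extends to the whole upper half-plane. Since $|m_d|\le2$ and $|u|\le2^{-1/2}$, we get $|G^\infty_{vv'}|<14$. This proves (5.4).

(c) Let $v,v'$ be the vertices of entries of two different lists $U_i,U_j$. Given $P$, they are independent and uniform. By (2.3) and (a), the first claim reduces to bounding $\mathbb E[|G_{vv'}|^2\mathbf 1_\Omega]$.

The Ward identity and the bound on $I$ give
$$\mathbb E\big[|G_{vv'}|^2\mathbf 1_{|G_{vv}|>K_0}\big]\le\psi I\lesssim\psi^2,$$
and likewise with $v$ and $v'$ exchanged. Applied at $z'=x+ity$ with $t\ge1$, they also give $\mathbb E|G_{vv'}(z')|^2\lesssim\psi/t$. If $ty>1$, use $\|G(z')\|\le1$ in place of the bound on $I$.

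The column norms of $G$ decrease with the height. So the resolvent identity yields
$$|G_{vv'}(z)-G_{vv'}(z')|\le t\big(\operatorname{Im}G_{vv}(z)\operatorname{Im}G_{v'v'}(z)\big)^{1/2}.$$
Altogether,
$$\mathbb E[|G_{vv'}|^2\mathbf 1_\Omega]\lesssim\psi^2+\psi/t+t^2\mathbb P(\Omega).$$
This is negligible for $t=\max(1,\omega^{-c'})$ with $c'$ small. The second claim follows from the first, together with (a), (3.2) and Lemma 4(b).

(d) Take a vertex site $1$ and edge sites $2,3,4$. By (4.2) and (a), up to a negligible error,
$$\mathbb E|\langle r\rangle|^2=\mathbb E\,r(h_1)\overline{r(h_2)}=u^2\sum_{a,b}\mathbb E\,Y_{ab}(h_1)\overline{r(h_2)}.$$
By (c) and Cauchy–Schwarz, we may replace $\tilde X$ by $X$ in each term, permute the ports, and change back, at negligible cost. A term with $a=b$ becomes $\mathbb E\,r(h_3)\overline{r(h_2)}=\mathbb E|\langle r\rangle|^2$. A term with $a\ne b$ becomes $\mathbb E\,R_{h_3h_4}\overline{r(h_2)}$, which is $O(1/N)$ by (3.1). Hence $(1-w^2)\mathbb E|\langle r\rangle|^2$ is negligible, and (2.2) finishes the proof. ∎

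## 6. The loop equation and the proof of Theorem 2

Let $0<\eta\le1$. Let $z,z_1,\dots,z_m\in\mathcal D_\kappa$ have modulus at most $4d$ and imaginary parts comparable to $\eta$. Let $\Phi:\mathbb C^m\to\mathbb C$ be smooth and bounded, with bounded first and second derivatives. Constants may now also depend on $\Phi$ and on the comparability constants.

Let $\chi=\chi(P)$ be either $1$ or the indicator that the graph is simple. Put
$$F=\chi\,\Phi\big(\eta W(z_1),\dots,\eta W(z_m)\big).$$
Define $F_j$ and $F_{\bar j}$ in the same way, with $\Phi$ replaced by its Wirtinger derivatives $\partial_j\Phi$ and $\bar\partial_j\Phi$.

Take two edge sites, and label the ports $h_1,h_1^*,h_2,h_2^*$ by $1,2,3,4$. Then $J=(12)(34)$. Exchanging ports $2$ and $3$ turns $P$ into $\hat P=P_0+\hat J$, where $\hat J=(13)(24)$. On irregular samples set $\hat P=P$. Hats denote quantities evaluated at $\hat P$.

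If $\hat P$ is simple and $P$ is not, then a sampled edge is a loop or part of a multiple edge. The expected number of such edges is $O(1)$. By symmetry, $\mathbb P(\chi\ne\hat\chi)=O(1/N)$.

Let a dot denote $w\partial_w=(w-w^{-1})\partial_z$, and put
$$\nu=\|X(z)\|+\sum_j\big(\|X(z_j)\|+\eta\|\dot X(z_j)\|\big).$$
By Cauchy's formula, $\nu\lesssim1$ and $\mathbb E\nu^2\lesssim\psi$.

We have $W=-u\partial_u\log\det(1-uPS)$. On regular samples, $\det(1-uPS)=\det(1-uP_0S)\det(1-JX)$. Therefore
$$\hat W-W=\operatorname{Tr}\big[(1-\hat JX)^{-1}\hat J\dot X-(1-JX)^{-1}J\dot X\big].$$
Put $V=X_{13}+X_{24}-X_{12}-X_{34}$. Note that $\dot V(\bar z)=\overline{\dot V(z)}$. Taylor expansion gives
$$\hat F-F=2\eta\sum_j\big(F_j\dot V(z_j)+F_{\bar j}\dot V(\bar z_j)\big)+O\big(\nu^2+\mathbf 1_{\chi\ne\hat\chi}\big).\tag{6.1}$$
When $\nu>1/2$, this holds because all terms are bounded.

We now combine three identities:
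$$n^{-1}\mathbb E[W(z)F]=\mathbb E[R_{12}F],\qquad\mathbb E[R_{13}F]=O(1/N),\qquad\mathbb E[X_{12}F]=\mathbb E[X_{13}\hat F].$$
They follow from the definition of $W$, from (3.1), and from Lemma 4(a), respectively. Expanding $R_{12}-R_{13}$ by (3.3), we obtain
$$\frac1n\mathbb E[W(z)F]=\mathbb E[X_{13}(\hat F-F)]+\mathbb E\big[\big((XJX)_{12}-(XJX)_{13}\big)F\big]+O(\mathcal R),\tag{6.2}$$
where
$$\mathcal R=N^{-1}+\mathbb E\|X\|^3+\mathbb E\big[(|R_{12}|+|R_{13}|)\mathbf 1_\Omega\big].$$

### Proof of Theorem 2(a)

Take $m=1$, $z_1=z$, $\eta=y$, $\chi=1$ and $\Phi(s)=\bar s(1+|s|^2)^{-1/2}$. Then $WF\ge|W|-1/y$. The two expectations on the right of (6.2) are $O(\psi)$, by (6.1) and Proposition 5. By (2.2) and (2.5),
$$\mathbb E|\operatorname{Tr}G-Nm_d|\lesssim\mathbb E|W|\lesssim1/y+N\mathcal R.\tag{6.3}$$
For $|x|\le2-\kappa$ and $1/N\le y\le1$, Proposition 7 gives $\mathcal R\lesssim\psi$, which is the claim. For $y<1/N$, apply (2.8) with $t=1/(Ny)$. Conditioning on simplicity costs only a constant factor. ∎

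We will also need a crude bound that includes the spectral edges:
$$\mathbb E|\operatorname{Tr}G(z)-Nm_d(z)|\le(2/y)^{C_d}\qquad(|x|\le2d,\ 0<y\le1).\tag{6.4}$$
Lemma 3 and Proposition 5 alone give $\mathcal R\lesssim\psi/y$. The constants in this bound and in (6.3) are polynomial in $1/\kappa$, since neither uses Section 5. As $z\in\mathcal D_y$, taking $\kappa=y$ proves (6.4). It too survives conditioning on simplicity.

### Proof of Theorem 2(b)

Assume (1.1). By passing to subsequences, we may assume $E\to E_0\in(-2,2)$. Let $z=E+\eta\zeta$ and $z_j=E+\eta\zeta_j$, with $\zeta,\zeta_j$ fixed in the upper half-plane. Then $\omega\to0$.

By Proposition 7 and Cauchy's formula, $\mathcal R$ and $\mathbb E\nu^3$ are $o(\psi)$. Similarly, in the expectation of a bounded variable times a quadratic expression in $X$ and $\eta\dot X$, we may replace $X$ by $\tilde X$ at cost $o(\psi)$.

**Step 1: two traces.** Let $z'=E+\eta\zeta'$, with $\zeta'$ in a compact subset of $\mathbb C\setminus\mathbb R$. Primes denote evaluation at $z'$. Define
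$$T_1=\operatorname{Tr}RR'=n^2\,\mathbb E[R_{13}R'_{13}\mid P],\qquad T_2=\operatorname{Tr}PRPR'=n^2\,\mathbb E[R_{13}R'_{24}\mid P].$$
Since $PR=uPS(1-uPS)^{-1}$, partial fractions give
$$T_2=-W+u\,\frac{W-W'}{u-u'}.$$
For $T_1$ we use
$$S^{-1}R=u(1+PR),\qquad qS^{-2}=1-(q-1)S^{-1},\qquad RS^{-1}R'=uu'\,\frac{R-R'}{u-u'}.$$
Computing $q\operatorname{Tr}(S^{-1}RR'S^{-1})$ once by the first identity and once by the other two gives
$$(1-ww')T_1=ww'(n+W+W')+(q-1)uu'\,\frac{\operatorname{Tr}R-\operatorname{Tr}R'}{u-u'}.$$

By (3.2) and Propositions 5 and 7(b),
$$\mathbb E(|W|+|\operatorname{Tr}R|)\le2n\,\mathbb E\|R_{U_1}\|\lesssim n\psi^{1/2}.$$
If $\operatorname{Im}z'<0$, then $|u-u'|\gtrsim1$ and $|1-ww'|\gtrsim\eta$. If $\operatorname{Im}z'>0$, then $|1-ww'|\gtrsim1$, and Cauchy's formula bounds the difference quotients in $L^1$ by $O(n\psi^{1/2}/\eta)$. In both cases,
$$\mathbb E\Big|T_1-\frac{n\,ww'}{1-ww'}\Big|+\mathbb E|T_2|\lesssim n^2\psi^{3/2}.\tag{6.5}$$
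By Cauchy's formula, the same bound holds after applying $\eta w'\partial_{w'}$ inside the absolute values.

**Step 2: the second expectation in (6.2) is $o(\psi)$.** We have
$$(XJX)_{13}=X_{11}X_{23}+X_{12}X_{13}+X_{13}X_{34}+X_{14}X_{33},$$
$$(XJX)_{12}=X_{11}X_{22}+X_{12}^2+X_{13}X_{24}+X_{14}X_{23}.$$
After replacing $X$ by $\tilde X$, each term in the first line is a cross entry of $R$ times a bounded function of one site. Its contribution is $O(1/N)$ by (3.1).

In the second line, each of the last two terms contributes $n^{-2}\mathbb E[T_2F]+o(\psi)$, with $z'=z$. This is $o(\psi)$ by (6.5).

In the first two terms, exchange ports $2$ and $3$. Then replace $\hat F$ by $F$, at cost $O(\mathbb E\nu^3+1/N)$. Their contribution becomes
$$\mathbb E[(X_{11}X_{33}+X_{13}^2)F]+o(\psi)=\mathbb E\big[(\langle r\rangle^2+n^{-2}T_1)F\big]+o(\psi),$$
again with $z'=z$. This is $o(\psi)$ by Proposition 7(d) and (6.5).

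**Step 3: the first expectation in (6.2).** Insert (6.1) and replace $X$ by $\tilde X$. The terms containing $\dot X_{12}$ or $\dot X_{34}$ are $O(1/N)$ by (3.1). The other terms produce $2\eta n^{-2}w'\partial_{w'}(T_1+T_2)$, evaluated at $z'=z_j$ and at $z'=\bar z_j$. By (6.5), this equals
$$\frac{2\eta}n\,\frac{ww'}{(1-ww')^2}$$
up to an error that is $o(\psi)$ in $L^1$. For $z'=z_j$ the displayed term is $O(1/N)$. Multiplying (6.2) by $n\eta$, we obtain
$$\mathbb E[\eta W(z)F]=\sum_j\frac{2\eta^2w\bar w_j}{(1-w\bar w_j)^2}\,\mathbb EF_{\bar j}+o(1),\qquad w_j=w(z_j).$$

Put $v_0=\sqrt{4-E_0^2}$. Then $w-w^{-1}\to-iv_0$ and $w\bar w_j\to1$. The identity $z-z'=(w-w')(1-1/(ww'))$ gives
$$\frac{1-w\bar w_j}{\eta}\to\frac{\zeta-\bar\zeta_j}{iv_0}.$$
Set $\tilde\xi_j=i\eta W(z_j)/v_0$. By (2.5) and part (a), $\tilde\xi_j-\xi_N(\zeta_j)\to0$ in $L^1$. After rescaling $\Phi$, we have proved that
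$$\mathbb E[\chi\,\tilde\xi_k\,\Phi(\tilde\xi)]=\sum_jC_{kj}\,\mathbb E[\chi\,\bar\partial_j\Phi(\tilde\xi)]+o(1),\qquad C_{kj}=-\frac2{(\zeta_k-\bar\zeta_j)^2}.\tag{6.6}$$

**Step 4: Gaussianity.** Let $\chi$ be the indicator of simplicity, and recall that $\mathbb E\chi\gtrsim1$. Taking $\Phi=1$ shows that the means tend to zero.

For $c_1,\dots,c_m\in\mathbb C$, let
$$\varphi_N(t)=\mathbb E\Big[\exp\Big(it\operatorname{Re}\sum_jc_j\tilde\xi_j\Big)\,\Big|\,\chi=1\Big].$$
Applying (6.6) and its complex conjugate gives
$$\varphi_N'(t)=-\frac t2\Big(\sum_{k,j}c_kC_{kj}\bar c_j\Big)\varphi_N(t)+o(1).$$
The error is bounded on compact sets of $t$, by part (a). Integrating, we find
$$\varphi_N(t)\to\exp\Big(-\frac{t^2}4\sum_{k,j}c_kC_{kj}\bar c_j\Big).$$
This is the characteristic function of $\operatorname{Re}\sum_jc_j\xi(\zeta_j)$. ∎

## 7. Proof of Theorem 1

We return to the uniform simple graph. Fix a smooth even function $\theta$ that equals $1$ on $[-1/2,1/2]$ and is supported in $[-1,1]$.

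**Compactly supported test functions.** For real $g\in C_c^2$, put $\tilde g(a+ib)=(g(a)+ibg'(a))\theta(b)$. The Helffer–Sjöstrand formula $g(s)=\pi^{-1}\int_{\mathbb C}\bar\partial\tilde g(\zeta)(s-\zeta)^{-1}d^2\zeta$ gives
$$\mathcal L_N(g)=\frac2\pi\operatorname{Re}\int_{\operatorname{Im}\zeta>0}\bar\partial\tilde g(\zeta)\,\xi_N(\zeta)\,d^2\zeta.\tag{7.1}$$
On this domain, $|\bar\partial\tilde g(a+ib)|\lesssim b\,\mathbf 1_{b\le1}(|g|+|g'|+|g''|)(a)$.

By Theorem 2(a), $\mathbb E|\xi_N(a+ib)|\lesssim1/b$ for $|a|\le\kappa/(2\eta)$ and $0<b\le1/\eta$. Hence
$$\mathbb E|\mathcal L_N(g)|\lesssim\|g\|_1+\|g'\|_1+\|g''\|_1\qquad\text{if }\operatorname{supp}g\subset\Big[-\frac\kappa{2\eta},\frac\kappa{2\eta}\Big].\tag{7.2}$$

Now fix $g$. The strip $b<\varepsilon$ contributes $O_g(\varepsilon)$ to (7.1) in $L^1$. On the rest of the support, Cauchy's formula gives $\mathbb E|\xi_N'|\lesssim\varepsilon^{-2}$. Thus (7.1) can be approximated in $L^1$, uniformly for large $N$, by real parts of fixed finite linear combinations of values of $\xi_N$. The same approximation applies to the limiting field $\xi$. By Theorem 2(b), $\mathbb E\mathcal L_N(g)\to0$, and $\mathcal L_N(g)$ converges in law to the right side of (7.1) with $\xi$ in place of $\xi_N$.

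To compute the variance, realize the limiting field as
$$\xi(\zeta)=\int_0^\infty\sqrt{2t}\,e^{it\zeta}\,dB_t,$$
where $B$ is a complex Brownian motion with $\mathbb E|B_t|^2=t$. By Stokes' formula,
$$\int_{\operatorname{Im}\zeta>0}\bar\partial\tilde g(\zeta)\,e^{it\zeta}\,d^2\zeta=\frac{\hat g(-t)}{2i}.$$
The limit is therefore $\pi^{-1}\operatorname{Im}\int_0^\infty\sqrt{2t}\,\hat g(-t)\,dB_t$. This is a centered Gaussian variable with variance
$$\frac1{\pi^2}\int_0^\infty t|\hat g(t)|^2dt=V_g.$$

**Schwartz test functions.** For a large fixed $M$, write $g=g_1+g_2+g_3$, where
$$g_1(a)=g(a)\theta(a/M),\qquad g_3(a)=g(a)\big(1-\theta(2\eta a/\kappa)\big).$$
The theorem holds for $g_1$, and $V_{g_1}\to V_g$ as $M\to\infty$. By (7.2), $\limsup_N\mathbb E|\mathcal L_N(g_2)|\to0$ as $M\to\infty$.

Finally, let $f_N(\lambda)=g_3((\lambda-E)/\eta)\,\theta(\lambda/(2d))$. The last factor equals $1$ on the spectrum of $H$ and on the support of $\rho_d$. Since $g$ is Schwartz and $\eta\to0$, we have $\|f_N\|_{C^k}\to0$ for every $k$.

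Apply the Helffer–Sjöstrand formula with the extension $\theta(y)\sum_{j\le k}f_N^{(j)}(x)(iy)^j/j!$. Its $\bar\partial$-derivative is $O_k(|y|^k\|f_N\|_{C^{k+1}})$. Taking $k\ge C_d$ and using (6.4) gives
$$\mathbb E|\mathcal L_N(g_3)|\lesssim\|f_N\|_{C^{k+1}}\to0.$$
Letting $N\to\infty$ and then $M\to\infty$ proves both assertions for $g$. ∎
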